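\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ass}{Assumption}
\renewcommand{\theass}{\Alph{ass}}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\title{The sharp domain of meromorphic continuation of the resolvent
on scattering manifolds with Gevrey coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
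\maketitle

\begin{abstract}
Let $P$ be a Schr\"odinger operator on an asymptotically conic manifold, and
suppose that the $k$-th derivatives of its coefficients with respect to $1/r$
are $O(\sigma^{-k}k!^2)$. We prove that $(P-\la^2)^{-1}$ continues
meromorphically to the region $|\la|-|\Re\la|<\sigma$, $\Re\la\ne0$, and that
the two parabolic arcs bounding this region from below can be a natural
boundary. This confirms an expectation of Galkowski and Zworski \cite{GZ},
formulated for potentials on the half-line, in an optimal form and for metric
perturbations in every dimension. The Gevrey index $2$ is also optimal: for
every larger index, and for a generic smooth scattering metric, the resolvent
need not, respectively does not, continue across any point of the continuous
spectrum.
\end{abstract}

\section{Introduction}

We consider a connected manifold $M=K\cup M_\infty$ of dimension $n\ge1$. Here
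$K$ is compact with non-empty interior, $M_\infty=[r_0,\infty)\times Y$ with
$r_0>0$, and $K\cap M_\infty=\{r_0\}\times Y$. The cross section $(Y,h)$ is a
closed Riemannian manifold, not necessarily connected. We allow $M$ to have a
boundary, contained in $K$, on which we impose the Dirichlet condition. Points
of $M_\infty$ are written $(r,y)$, and we put $x=1/r$.

Let $g$ be a smooth metric and $V$ a smooth real function on $M$. On $M_\infty$
we describe $g$ by a positive symmetric endomorphism $A$ of $\R\oplus TY$: the
squared length of the vector $s\pa_r+\eta$, $\eta\in TY$, is
\[
A(s,r\eta)\cdot(s,r\eta),
\]
where the dot is the inner product $1\oplus h$. Thus $A=I$ is the cone
$dr^2+r^2h$. For a function $a$ on an interval, with values in a Banach space,
we set
\[
\norm{a}_{s,\sigma}=\sup_{k\ge0}\ \sup_x\ \sigma^k\,k!^{-s}\,\norm{a^{(k)}(x)},
\]
and we write $a\in\G^{s,\sigma}$ if this is finite.

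\begin{ass}\label{ass}
As functions of $x\in[0,1/r_0]$ with values in the continuous sections over
$Y$, both $A$ and $V$ belong to $\G^{2,\sigma}$, where $\sigma>0$. At $x=0$ we
have $A=I$ and $V=0$.
\end{ass}

Long-range terms of size $1/r$ are allowed in all the coefficients. Let
$P=-\Delta_g+V$ and $\Res(\la)=(P-\la^2)^{-1}$ for $\Im\la>0$. The resonances
of $P$ are the poles of the continuation of $\Res(\la)$ to the lower half-plane,
so they are defined only where such a continuation exists. We determine this
region in the plane cut along $i(-\infty,0]$. Set
\[
\Omega_\sigma=\{\Im\la>0\}\cup
\bigl\{\la\bigm|\Re\la\neq0,\ |\la|-|\Re\la|<\sigma\bigr\}.
\]
The last inequality is equivalent to $(\Im\la)^2<\sigma^2+2\sigma|\Re\la|$.

\begin{thm}\label{thm:main}
Under Assumption~\ref{ass}, $\Res(\la):L^2_{\rm comp}\to H^1_{\rm loc}$ continues
meromorphically to $\Omega_\sigma$, with poles of finite rank. Near each
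$\la_0\in\Omega_\sigma$ it is meromorphic as a family of bounded operators
$e^{-\beta r}H^{-1}\to e^{\beta r}H^1$, for every $\beta>\max(0,-\Im\la_0)$.
\end{thm}

The parabolic arcs cannot be moved. We say that a curve is a \emph{natural
boundary} of the resolvent if the $B(L^2(K))$-valued function
$1_K\Res(\la)1_K$ has no meromorphic continuation across any of its points.

\begin{thm}\label{thm:sharp}
Let $n\ge2$ and $\sigma>0$. There is a rotationally symmetric metric on $\R^n$
which satisfies Assumption~\ref{ass} with $V=0$, and for which the arcs
\[
\bigl\{\la\bigm|\Im\la<0,\ \Re\la\ne0,\ |\la|-|\Re\la|=\sigma\bigr\}
\]
are a natural boundary of the resolvent.
\end{thm}

The index $2$ cannot be increased either. Recall that $g$ is a \emph{scattering
metric} in the sense of Melrose \cite{Me} if $g=x^{-4}dx^2+x^{-2}\tilde h$ on
$M_\infty$, where the symmetric tensor $\tilde h$ is smooth up to $x=0$ and
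restricts to a metric on $\{x=0\}$. Let $X^s$ be the space of real smooth
functions on $[0,1/r_0]\times Y$ which vanish to infinite order at $x=0$ and at
$x=1/r_0$, and which belong to $\G^{s,1}$ with values in $C^l(Y)$ for every $l$.
This is a Fr\'echet space. We extend its elements by zero to $K$.

\begin{thm}\label{thm:generic}
Let $g$ be a scattering metric on a manifold $M$ without boundary, let $n\geq 2$,
$V=0$ and $s>2$. For all $w$ in a dense $G_\delta$ subset of $X^s$, the real
axis is a natural boundary of the resolvent of $e^{2w}g$. The same holds for a
dense $G_\delta$ set of scattering metrics on $M$, in the $C^\infty$ topology
(of $g$ on $K$ and of $\tilde h$ up to $x=0$).
\end{thm}

\begin{rem}
If Assumption~\ref{ass} holds for every $\sigma$, for instance if the
coefficients are Gevrey of index less than $2$, then Theorem~\ref{thm:main}
gives a continuation to $\C\setminus i(-\infty,0]$. No bound on derivatives in
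$y$ is used in its proof.
\end{rem}

The proof of Theorem~\ref{thm:main} has two ingredients. We first show that a
function in $\G^{2,\sigma}$ is the sum of a function holomorphic in the sector
$|\arg r|<\theta$ and a remainder $O(e^{-\gamma r})$, whenever
$\gamma<2\sigma\cot(\theta/2)$. We then show that an operator with coefficients
of this form has a resolvent which continues to
\[
-\theta<\arg\la\le0,\qquad \Im\la>-\gamma/2 .
\]
As $\theta$ varies, the corner of this region traces the parabola. The
difficulty in the second step is that complex scaling applies to analytic data
only, while the remainder produces data which are merely exponentially
decaying. We remove the non-analytic part of such data by solving a coercive
problem on $\R\times Y$, with an absorbing term supported in a bounded interval
of the radial momentum. What is left over is band-limited in $r$, and it can be
scaled. Theorems~\ref{thm:sharp} and \ref{thm:generic} follow from the Baire
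theorem and a computation of the first variation of the resolvent.

On asymptotically hyperbolic manifolds, smoothness at infinity suffices for the
continuation of the resolvent outside a discrete set (Mazzeo and Melrose
\cite{MM}, Guillarmou \cite{Gu}). For scattering metrics, Melrose \cite{Me}
constructed the resolvent up to the real axis, and Wunsch and Zworski \cite{WZ}
continued it to a conic neighborhood of the real axis under an analyticity
assumption at infinity. Theorems~\ref{thm:main} and \ref{thm:generic} show how
much of that assumption is needed on the Gevrey scale. It is generally expected
that smoothness alone is not enough, but we do not know an earlier proof of
this for scattering metrics.

Gevrey-2 regularity in $1/r$ was introduced into the subject by Gajic and
Warnick \cite{GW1,GW2,GW3} in order to define quasinormal modes of black holes
(see also \cite{St} for an approach by complex scaling). For $-\pa_r^2+V$ on a
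half-line they defined resonances in a region which widens like a parabola but
is confined to a sector \cite{GW1}. For the same operator Galkowski and Zworski
\cite{GZ} removed the restriction on the angle, and obtained the cut half-plane
$\Im\la>-\sigma/2$. They derived the curve $|\la|-|\Re\la|=\sigma$
heuristically, and they expected that the advantages of the two regions could
be combined (\cite{GZ}, Remark~4). Theorem~\ref{thm:main} does this, and it is
new already on the half-line.

The splitting of a Gevrey-2 coefficient into an analytic and an exponentially
decaying part is the strategy of \cite{GZ}, where Borel summation gives the
rates $\gamma<\sigma$ and the weighted resolvent estimate is proved by an ODE
argument. We use instead almost analytic extensions of the type studied by
Dyn'kin \cite{Dy}. On $\R^n$, sums of dilation analytic and exponentially
decaying potentials were treated by distortions in momentum space
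\cite{Sig,Cy,Na}, and our absorbing term plays a similar role. The comparison
with an operator on $\R\times Y$, which makes the Fourier transform in $r$
available on a scattering manifold, is a device of Ito and Nakamura
\cite{IN1,IN2}. The scaling itself is that of Aguilar and Combes \cite{AC}, in
the exterior form of Simon \cite{Sim}.

The decomposition of Gevrey functions is proved in Section~2. Section~3
introduces the quadratic forms and their scaling, and Section~4 contains the
weighted estimate for analytic coefficients. Theorem~\ref{thm:main} is proved
in Section~5, and Theorems~\ref{thm:sharp} and \ref{thm:generic} in Section~6.
Some elementary Gevrey estimates are collected in Appendix~A.

We write $B(X)$ for the bounded operators on $X$. The pairing
$\pair{\cdot}{\cdot}$ of a space with its dual, and the dot product, are complex
\emph{bilinear}. An operator family is called finitely meromorphic if it is
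meromorphic and its singular Laurent coefficients have finite rank. We put
$\mu=(n-1)/2$, we denote the volume element of $h$ by $dy$, and we extend $r$ to
$M$ by $r=r_0$ on $K$.

\section{Decomposition of Gevrey functions}

In this section $a\in\G^{2,\sigma}$ is a function on $[0,1/r_0]$ with values in
a real Banach space. Its extensions take values in the complexification.

\subsection{Almost analytic extension}

\begin{lem}\label{lem:aa}
Let $0<\sigma_1<\sigma$. There is a $C^1$ function $\tilde a(x+it)$ on
$0\le x\le1/r_0$, $t\in\R$, such that $\tilde a(x)=a(x)$,
$\tilde a(x-it)=\overline{\tilde a(x+it)}$ and
\[
\norm{\bar\pa\tilde a(x+it)}\le Ce^{-\sigma_1/|t|}.
\]
\end{lem}

\begin{proof}
Take $\sigma'\in(\sigma_1,\sigma)$ and a real even
$\chi\in C_0^\infty(-\sigma,\sigma)$ equal to $1$ on $[-\sigma',\sigma']$. We set
\[
\tilde a(x+it)=\sum_{k=0}^\infty a^{(k)}(x)\frac{(it)^k}{k!}\chi(kt).
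\]
By Stirling's formula, $k!\,(|t|/\sigma)^k\le e(k+1)e^{-k}$ if $k|t|\le\sigma$.
Hence the $k$-th term and its first derivatives are $O((k+1)^3e^{-k})$,
uniformly in $(x,t)$, and $\tilde a$ is $C^1$. Termwise differentiation gives
\[
2\bar\pa\tilde a=\sum_{k=0}^\infty\frac{(it)^k}{k!}
\Bigl(a^{(k+1)}(x)\bigl(\chi(kt)-\chi((k+1)t)\bigr)+ik\,a^{(k)}(x)\chi'(kt)\Bigr).
\]
The $k$-th term here is again $O((k+1)^3e^{-k})$, and it vanishes if
$(k+1)|t|\le\sigma'$. Summing over $k>\sigma'/|t|-1$, we obtain the bound.
\end{proof}

\subsection{The angle and the rate of decay}

\begin{prop}\label{prop:dec}
Let $0<\theta<\pi/2$ and $0<\gamma<2\sigma\cot(\theta/2)$. There is a holomorphic
function $a_0$ on $S=\{z\mid|\arg z|<\theta,\ |z|>r_0\}$, real on the real axis,
such that $a_0(z)\to a(0)$ uniformly as $|z|\to\infty$ in $S$, and
\[
\norm{a(1/r)-a_0(r)}\le Ce^{-\gamma r},\qquad r>r_0.
\]
\end{prop}

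\begin{proof}
Choose $\theta_1\in(\theta,\pi/2)$ and $\sigma_1<\sigma$ with
$\frac\gamma2\tan\frac{\theta_1}2<\sigma_1$. Let $b(z)=\tilde a(1/z)$, with
$\tilde a$ from Lemma~\ref{lem:aa}. Then $b(z)\to a(0)$ as $|z|\to\infty$.
Writing $\varphi=\arg z$, we have $|\Im(1/z)|=|\sin\varphi|/|z|$, so that
\begin{equation}\label{eq:dbar}
\norm{\bar\pa b(z)}\le C\exp\bigl(-\sigma_1|z|/|\sin\varphi|\bigr),\qquad z\in S.
\end{equation}
Put $\zeta=\gamma(1+i\cot\theta_1)$. Then
\begin{equation}\label{eq:zeta}
\Re(\zeta z)=\gamma|z|\,\frac{\sin(\theta_1-\varphi)}{\sin\theta_1}.
\end{equation}
Since $\sin\varphi\,\sin(\theta_1-\varphi)\le\sin^2(\theta_1/2)$, on
$S_+=S\cap\{\Im z>0\}$ we have
\[
\Re(\zeta z)\le\frac\gamma2\tan\frac{\theta_1}2\cdot\frac{|z|}{\sin\varphi}.
\]
By \eqref{eq:dbar}, $e^{\zeta z}\bar\pa b(z)=O(e^{-c|z|})$ on $S_+$ with some
$c>0$. The Cauchy transform of a bounded integrable function is bounded and
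continuous. Therefore
\[
b_+(z)=\frac{e^{-\zeta z}}\pi\int_{S_+}
\frac{e^{\zeta z'}\,\bar\pa b(z')}{z-z'}\,d\Re z'\,d\Im z'
\]
is continuous, $\norm{b_+(z)}\le Ce^{-\Re(\zeta z)}$, and
$\bar\pa b_+=1_{S_+}\bar\pa b$ in the sense of distributions. By
\eqref{eq:zeta}, $b_+$ decays exponentially in all of $S$, and it is
$O(e^{-\gamma r})$ on the real axis. The function
$a_0(z)=b(z)-b_+(z)-\overline{b_+(\bar z)}$ satisfies $\bar\pa a_0=0$ in $S$,
and it has the required properties.
\end{proof}

\section{Quadratic forms and exterior scaling}

In Sections~3 and 4 we suppose Assumption~\ref{ass}, and we fix
$\theta\in(0,\pi/2)$ and $0<\gamma<2\sigma\cot(\theta/2)$.

\subsection{The analytic reference operator}

Let $H^1$ be the closure of the test functions on the interior of $M$ in the
Sobolev norm of $g$, and let $H^{-1}$ be its dual. We set
$H^{\pm1}_\alpha=e^{\alpha r}H^{\pm1}$. These spaces increase with $\alpha$, and
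$H^{-1}_{-\alpha}$ is the dual of $H^1_\alpha$. We define
$Q(\la):H^1\to H^{-1}$ by
\[
\pair{Q(\la)u}{v}=\int_M\bigl(g(\nabla u,\nabla v)+(V-\la^2)uv\bigr)\,dv_g .
\]
Then $\Res(\la)=Q(\la)^{-1}\iota$, where $\iota u=u\,dv_g$. On $M_\infty$ we
write $\tilde u=r^\mu u$. The part of the integral over $M_\infty$ equals
\begin{equation}\label{eq:form}
\iint\bigl(B\,D\tilde u\cdot D\tilde v+m(V-\la^2)\tilde u\tilde v\bigr)\,dr\,dy,
\qquad D=\Bigl(\pa_r-\frac\mu r,\ \frac1r\nabla_Y\Bigr),
\end{equation}
with $m=(\det A)^{1/2}$ and $B=mA^{-1}$. The $H^1$ norm on $M_\infty$ is
equivalent to the norm of $(\tilde u,\pa_r\tilde u,r^{-1}\nabla_Y\tilde u)$ in
$L^2(dr\,dy)$.

We apply Proposition~\ref{prop:dec} to $A$ and $V$, and obtain $A_0(z)$ and
$V_0(z)$. Let $m_0=(\det A_0)^{1/2}$ and $B_0=m_0A_0^{-1}$. We take $R_0>r_0$ so
large that these are holomorphic in $\Sigma=\{|\arg z|<\theta,\ |z|>R_0\}$, and
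\begin{equation}\label{eq:small}
|A_0-I|,\ |B_0-I|,\ |m_0-1|,\ |V_0|\ \le\ \tfrac12\cos\theta
\qquad\text{on }\Sigma\times Y.
\end{equation}
Replacing $(A,V)$ by $(A_0,V_0)$ on $\{r>R_0\}$, we obtain a metric $g_0$ and a
real potential, with bounded measurable coefficients. Let $Q_0(\la)$ be the
corresponding operator, and let $\iota_0u=u\,dv_{g_0}$. The coefficients of
$W(\la)=Q(\la)-Q_0(\la)$ are $O(e^{-\gamma r})$, and hence
\begin{equation}\label{eq:W}
W(\la):H^1_\alpha\to H^{-1}_{\alpha-\gamma},\qquad
\iota-\iota_0:e^{\alpha r}L^2\to H^{-1}_{\alpha-\gamma}
\end{equation}
are bounded for every $\alpha$.

For bounded $\alpha$, the form of $e^{-\alpha r}Q(\la)e^{\alpha r}-Q(\la)$ does
not depend on $\la$ and is at most
\begin{equation}\label{eq:conj}
C|\alpha|\bigl(\norm u_{H^1}\norm v_{L^2}+\norm u_{L^2}\norm v_{H^1}\bigr).
\end{equation}
The same is true of $Q_0$. By the Lax--Milgram lemma, for large $\tau>0$,
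\begin{equation}\label{eq:iso}
Q(i\tau),\ Q_0(i\tau):H^1_\alpha\to H^{-1}_\alpha
\quad\text{are isomorphisms for }|\alpha|\le\gamma .
\end{equation}
The inverses for different $\alpha$ are restrictions of one another.

\subsection{The scaled operator}

Let $R>R_0$, and set
\[
z_t(r)=R+e^t(r-R)\quad(r\ge R),\qquad
t\in\mathcal T=\{|\Re t|<1,\ |\Im t|<\theta\}.
\]
Then $z_t(r)\in\Sigma$, its argument lies between $0$ and $\Im t$, and
$|z_t(r)|$ is comparable to $r$, uniformly in $t$. We define
$Q_{0,t}(\la):H^1\to H^{-1}$ by the form which agrees with that of $Q_0(\la)$
on $\{r\le R\}$, and whose part over $\{r>R\}$ is
\[
\iint\Bigl(B_0(z_t)D_t\tilde u\cdot D_t\tilde v
+m_0(z_t)\bigl(V_0(z_t)-\la^2\bigr)\tilde u\tilde v\Bigr)e^t\,dr\,dy ,
\]
where $D_t=(e^{-t}\pa_r-\mu/z_t,\ z_t^{-1}\nabla_Y)$. This family is holomorphic
in $(t,\la)$. For real $t$, let $U_t$ be the automorphism of $H^1$ which leaves
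$u$ unchanged on $\{r\le R\}$ and replaces $\tilde u(r,y)$ by
$\tilde u(z_t(r),y)$ on $\{r>R\}$. A change of variables shows
\begin{equation}\label{eq:cov}
\pair{Q_{0,t}(\la)U_tu}{U_tv}=\pair{Q_0(\la)u}{v},\qquad -1<t<1 .
\end{equation}

\begin{lem}\label{lem:fred}
{\rm(i)} If $\tau>0$ is large, $Q_{0,t}(i\tau)$ is invertible for all
$t\in\mathcal T$.

{\rm(ii)} For each $t\in\mathcal T$, $Q_{0,t}(\la)^{-1}$ is finitely meromorphic
in the sector $0<\arg\la+\Im t<\pi$.
\end{lem}

\begin{proof}
The arguments of $e^{-t}$ and $e^tz_t^{-2}$ lie in $(-\theta,\theta)$. By
\eqref{eq:small}, for $v=\bar u$ the terms of the integrand which are quadratic
in the derivatives have real part at least
\begin{equation}\label{eq:ell}
\tfrac12\cos\theta\,|e^t|\bigl(|e^{-t}\pa_r\tilde u|^2
+|z_t^{-1}\nabla_Y\tilde u|^2\bigr).
\end{equation}
Also $\Re(e^tm_0(z_t))\ge\frac12|e^t|\cos\theta$. Hence
$\Re\pair{Q_{0,t}(i\tau)u}{\bar u}\ge c\norm u_{H^1}^2$ for large $\tau$,
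uniformly in $t$. This proves (i).

Now fix $t$ and $\la$ as in (ii). As $r\to\infty$, the coefficients of the
integrand with $v=\bar u$ converge uniformly to those of
\[
e^{-t}\bigl(|\pa_r\tilde u|^2+|r^{-1}\nabla_Y\tilde u|^2\bigr)-\la^2e^t|\tilde u|^2 .
\]
Let $\psi_\infty=\pi/2-\arg\la$. The numbers $e^{i\psi_\infty}e^{-t}$ and
$-e^{i\psi_\infty}\la^2e^t$ have the arguments $\pm(\pi/2-\arg\la-\Im t)$, and so
they have positive real parts. It follows also that $|\psi-\Im t|<\pi/2$ for all
$\psi$ between $0$ and $\psi_\infty$. Let $\psi(r)$ be smooth and monotone, equal
to $0$ for $r\le R'$ and to $\psi_\infty$ for $r\ge R'+1$. We take $R'$ large, and
use \eqref{eq:ell} on $\{R<r\le R'\}$ and the limiting form on $\{r>R'\}$. The
terms containing $\psi'$ are of lower order and compactly supported. We obtain
\[
\Re\pair{Q_{0,t}(\la)u}{e^{i\psi}\bar u}
\ge c\norm u_{H^1}^2-C\norm u_{L^2(r\le R'+1)}^2 .
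\]
Thus $e^{i\psi}Q_{0,t}(\la)$ is the sum of an invertible and a compact operator.
Now (ii) follows from (i) and the analytic Fredholm theorem.
\end{proof}

\subsection{Analytic data}

Let $0<\phi<\theta$. We call $f\in H^{-1}$ \emph{$\phi$-analytic} if
\[
\pair fv=\pair{f^c}v+\int_R^\infty\!\!\int_YF(r)\,\tilde v\,dy\,dr ,
\]
where $f^c\in H^{-1}$ annihilates every $v$ which vanishes on $\{r\le R\}$, and
$F$ is an entire $L^2(Y)$-valued function satisfying
\[
\norm{F(R+\zeta)}\le Ce^{-c|\zeta|},\qquad -\delta\le\arg\zeta\le\phi+\delta,
\]
for some $c>0$ and $0<\delta<\min(\theta,\theta-\phi)$. In this case we define
$f_t$ by replacing $F(r)$ with $e^tF(z_t(r))$. It is a holomorphic
$H^{-1}$-valued function of $t\in\mathcal T$, $-\delta<\Im t<\phi+\delta$, and
$\pair{f_t}{U_tv}=\pair fv$ for real $t$.

\begin{lem}\label{lem:AC}
If $f$ and $f'$ are $\phi$-analytic, then
\[
\pair{Q_0(\la)^{-1}f}{f'}=\pair{Q_{0,i\phi}(\la)^{-1}f_{i\phi}}{f'_{i\phi}}
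\]
as meromorphic functions on $0<\arg\la<\pi-\phi$.
\end{lem}

\begin{proof}
For large $\tau$, the function $\pair{Q_{0,t}(i\tau)^{-1}f_t}{f'_t}$ is
holomorphic in $t$ by Lemma~\ref{lem:fred}(i). By \eqref{eq:cov} it is constant
for real $t$, so its values at $t=0$ and $t=i\phi$ agree. This is the identity
for $\la=i\tau$, and it extends to the sector by Lemma~\ref{lem:fred}(ii).
\end{proof}

\section{Continuation in exponentially weighted spaces}

For $\beta>0$ we set
\[
\mathcal O_{\theta,\beta}=\{\Im\la>0\}\cup
\{\la\neq0\mid-\theta<\arg\la\le0,\ \Im\la>-\beta\}.
\]

\begin{prop}\label{prop:weight}
$Q_0(\la)^{-1}:H^{-1}_{-\beta}\to H^1_\beta$ has a finitely meromorphic
continuation to $\mathcal O_{\theta,\beta}$.
\end{prop}

The upper half-plane is covered by Lemma~\ref{lem:fred} with $t=0$. Let
$\xi-i\eta$ be any other point of $\mathcal O_{\theta,\beta}$, so that $\xi>0$
and $0\le\eta<\min(\beta,\xi\tan\theta)$. We choose $\phi\in(0,\theta)$ with
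\begin{equation}\label{eq:phi}
\eta<\xi\tan\phi<\beta .
\end{equation}
If $\e_0>0$ is small, then on the rectangle
\[
\Lambda=\{\la\mid|\Re\la-\xi|<\e_0,\ -\eta-\e_0<\Im\la<1\}
\]
we have, with some $c_0>0$,
\begin{equation}\label{eq:rect}
-\phi<\arg\la<\pi/2,\qquad \Im\la^2+2\xi\beta\ge c_0 .
\end{equation}
The next lemma says that exponentially decaying data are analytic modulo the
range of $Q_0(\la)$.

\begin{lem}\label{lem:key}
If $R$ is large, there is a holomorphic family of bounded operators
$E(\la):H^{-1}_{-\beta}\to H^1_{-\beta}$, $\la\in\Lambda$, with the following
properties. For every $f\in H^{-1}_{-\beta}$,
\[
T(\la)f:=f-Q_0(\la)E(\la)f
\]
is $\phi$-analytic, and $T_\phi(\la)f:=(T(\la)f)_{i\phi}$ defines a holomorphic
family of bounded operators $H^{-1}_{-\beta}\to H^{-1}$.
\end{lem}

\begin{proof}
\noindent{\bf Step 1.} We choose the absorbing term. For $\rho\in\R$ let
\[
\ell(\rho,\la)=(\rho+i\beta)^2-\la^2-iq(\rho),\qquad q=L'\,1_{[-\xi,L]},
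\]
with constants $L,L'>0$. For $\e>0$ we have
\[
\Re\bigl((\e+i)\ell\bigr)
=\e(\rho^2-\beta^2-\Re\la^2)-2\beta\rho+\Im\la^2+q(\rho).
\]
By \eqref{eq:rect}, this is at least $\e\rho^2+c_0/2$ for $\rho\le-\xi$ and
$\la\in\Lambda$, provided $\e$ is small. We fix such an $\e$. We next take $L$ so
large that the expression is at least $\e\rho^2/2$ for $\rho\ge L$, and finally
$L'$ so large that it is at least $1$ on $[-\xi,L]$. Then
\begin{equation}\label{eq:coer}
\Re\bigl((\e+i)\ell(\rho,\la)\bigr)\ge c(1+\rho^2),\qquad
\rho\in\R,\ \la\in\Lambda .
\end{equation}

\noindent{\bf Step 2.} We solve a problem on $\R\times Y$. Let $R_1>R_0$ and
$\hat r=\max(r,R_1)$. Let $\mathcal K$ be the space of functions $w$ with
$(w,\pa_rw,\hat r^{-1}\nabla_Yw)\in L^2(\R\times Y)$. We define
$\mathcal L_0(\la):\mathcal K\to\mathcal K'$ by
\[
\pair{\mathcal L_0(\la)w}{w'}=\iint\Bigl((\pa_r-\beta)w\,(\pa_r+\beta)w'
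+\frac{\nabla_Yw\cdot\nabla_Yw'}{\hat r^2}-\la^2ww'\Bigr)dr\,dy .
\]
Let $\hat w(\rho)$ be the unitary Fourier transform of $w$ in $r$, and let
$q(D_r)$ be the Fourier multiplier with symbol $q$. Then
\[
\pair{(\mathcal L_0(\la)-iq(D_r))w}{\bar w}
=\int\ell(\rho,\la)\norm{\hat w(\rho)}_{L^2(Y)}^2\,d\rho
+\norm{\hat r^{-1}\nabla_Yw}^2 .
\]
By \eqref{eq:coer} and the Lax--Milgram lemma, $\mathcal L_0(\la)-iq(D_r)$ is
invertible. The bound on the inverse is independent of $\la\in\Lambda$ and of
$R_1$.

We define $\mathcal L(\la)$ by keeping the above integrand on $\{r<R_1\}$, and
replacing it on $\{r>R_1\}$ by
\[
B_0\,D(e^{-\beta r}w)\cdot D(e^{\beta r}w')+m_0(V_0-\la^2)ww' .
\]
Since $B_0\to I$, $m_0\to1$ and $V_0\to0$ at infinity, the norm of
$\mathcal L(\la)-\mathcal L_0(\la)$ tends to zero as $R_1\to\infty$, uniformly on
$\Lambda$. We fix $R_1$ so that $\mathcal L(\la)-iq(D_r)$ is invertible on
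$\Lambda$, and we let $R\ge R_1+2$.

\noindent{\bf Step 3.} We transfer the solution to $M$. Let $j(r)$ be smooth,
with $j=0$ for $r\le R_1$ and $j=1$ for $r\ge R_1+1$. The maps
\[
J_\pm:\mathcal K\to H^1_{\pm\beta},\qquad J_\pm w=j\,r^{-\mu}e^{\pm\beta r}w,
\]
are bounded. Given $f\in H^{-1}_{-\beta}$, let $w\in\mathcal K$ be the solution of
\[
\pair{(\mathcal L(\la)-iq(D_r))w}{w'}=\pair f{J_+w'}
\qquad\text{for all }w'\in\mathcal K,
\]
and set $E(\la)f=J_-w$. A test function $v$ supported in $\{r>R_1+1\}$ is $J_+w'$
with $w'=e^{-\beta r}\tilde v$, and by \eqref{eq:form} we have
$\pair{Q_0(\la)J_-w}v=\pair{\mathcal L(\la)w}{w'}$. Therefore
\[
\pair{T(\la)f}v=\iint F\,\tilde v\,dr\,dy,\qquad F=-ie^{-\beta r}q(D_r)w .
\]
By density this holds for all $v\in H^1$ vanishing on $\{r\le R\}$. The function
\[
F(z)=-\frac{iL'}{\sqrt{2\pi}}\int_{-\xi}^Le^{(i\rho-\beta)z}\,\hat w(\rho)\,d\rho
\]
is entire, and
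\[
\norm{F(z)}_{L^2(Y)}\le C\norm w_{L^2}
\exp\bigl(-\beta\Re z+\max(\xi\Im z,-L\Im z)\bigr).
\]
By \eqref{eq:phi} we can choose $\delta>0$ so small that
$\xi\tan(\phi+\delta)<\beta$ and $L\tan\delta<\beta$. Hence $T(\la)f$ is
$\phi$-analytic. The last estimate also shows that $T_\phi(\la)f-T(\la)f$ is the
image of $w$ under a fixed bounded operator $\mathcal K\to H^{-1}$. Since the map
$f\mapsto w$ is bounded and holomorphic in $\la$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weight}]
Let $f,f'\in H^{-1}_{-\beta}$ and $\la\in\Lambda$ with $\Im\la>0$. We omit $\la$
from the notation. We have $Q_0^{-1}f=Ef+Q_0^{-1}Tf$ and $f'=Q_0Ef'+Tf'$. The form
of $Q_0$ is symmetric, so
\[
\pair{Q_0^{-1}f}{f'}=\pair{Ef}{f'}+\pair{Tf}{Ef'}+\pair{Q_0^{-1}Tf}{Tf'} .
\]
By Lemma~\ref{lem:AC}, outside the poles of $Q_{0,i\phi}^{-1}$ the last term equals
$\pair{Q_{0,i\phi}^{-1}T_\phi f}{T_\phi f'}$. By Lemmas~\ref{lem:fred} and
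\ref{lem:key} and \eqref{eq:rect}, the resulting expression is a finitely
meromorphic family of bounded bilinear forms on $H^{-1}_{-\beta}$, defined on all of
$\Lambda$. This is the continuation to $\Lambda$. If two such rectangles intersect,
their intersection is connected and meets the upper half-plane, so the two
continuations agree there.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Let $\la_0\in\Omega_\sigma$. Since $P$ is real, complex conjugation exchanges $\la$
and $-\bar\la$, and it suffices to consider $\Re\la_0>0$, $\Im\la_0\le0$. (The
argument below also covers the upper half-plane.) Write
$\la_0=|\la_0|e^{-i\omega}$ with $0\le\omega<\pi/2$. Then
\[
|\Im\la_0|\tan(\omega/2)=|\la_0|(1-\cos\omega)=|\la_0|-\Re\la_0<\sigma .
\]
Hence, for any $\beta>|\Im\la_0|$ close enough to $|\Im\la_0|$, we can choose
$\theta$ and $\gamma$ with
\[
\omega<\theta<\pi/2,\qquad 2\beta<\gamma<2\sigma\cot(\theta/2).
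\]
We have $\la_0\in\mathcal O_{\theta,\beta}$. We construct $Q_0$ with these $\theta$
and $\gamma$, and we denote by $G(\la):H^{-1}_{-\beta}\to H^1_\beta$ the continuation
of $Q_0(\la)^{-1}$ given by Proposition~\ref{prop:weight}. By \eqref{eq:W},
$I+W(\la)G(\la)$ is a finitely meromorphic family on $H^{-1}_{-\beta}$.

The perturbation $W$ is of second order, so $WG$ need not be compact. Let $\tau$ be
as in \eqref{eq:iso}. We have
\begin{align*}
G(\la)&=G(i\tau)+(\la^2+\tau^2)\,Q_0(i\tau)^{-1}\iota_0\,G(\la),\\
W(\la)&=W(i\tau)-(\la^2+\tau^2)(\iota-\iota_0).
\end{align*}
The first identity holds for $\Im\la>0$, and hence on $\mathcal O_{\theta,\beta}$.
It follows that
\begin{equation}\label{eq:fredholm}
I+W(\la)G(\la)=Q(i\tau)Q_0(i\tau)^{-1}+(\la^2+\tau^2)\,Z\,G(\la),
\end{equation}
where
\[
Z=W(i\tau)Q_0(i\tau)^{-1}\iota_0-(\iota-\iota_0).
\]
The first term on the right of \eqref{eq:fredholm} is invertible on
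$H^{-1}_{-\beta}$ by \eqref{eq:iso}. By \eqref{eq:W} and \eqref{eq:iso}, $Z$ is
bounded from $e^{(\gamma-\beta)r}L^2$ to $H^{-1}_{-\beta}$. Since
$\gamma-\beta>\beta$, the inclusion $H^1_\beta\subset e^{(\gamma-\beta)r}L^2$ is
compact. Thus the second term is a finitely meromorphic family of compact
operators, and it vanishes at $\la=i\tau$. By the meromorphic Fredholm theorem
(\cite{RS}, Theorem~XIII.13), $(I+W(\la)G(\la))^{-1}$ is finitely meromorphic on the
connected set $\mathcal O_{\theta,\beta}$.

For $\Im\la>0$ we have $Q(\la)G(\la)=I+W(\la)G(\la)$. Therefore
\[
Q(\la)^{-1}=G(\la)\bigl(I+W(\la)G(\la)\bigr)^{-1}:H^{-1}_{-\beta}\to H^1_\beta ,
\]
and the right-hand side continues the resolvent to $\mathcal O_{\theta,\beta}$. The
statement for larger $\beta$ follows by inclusion of the spaces. Any two of the sets
$\mathcal O_{\theta,\beta}$ have a connected intersection, so the continuations are
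compatible. This proves Theorem~\ref{thm:main}. \qed

\section{Proof of Theorems \ref{thm:sharp} and \ref{thm:generic}}

In this section $n\ge2$, $V=0$, and $g$ is a scattering metric. Let $X$ be a
Fr\'echet space of real smooth functions on $M$ which vanish on $K$, continuously
embedded in $L^\infty(M)$. We denote by $\Res_w$ and $Q_w$ the operators
associated with $g_w=e^{2w}g$. Thus
\[
\pair{Q_w(\la)u}v=\int_M\bigl(e^{(n-2)w}g(\nabla u,\nabla v)
-\la^2e^{nw}uv\bigr)\,dv_g .
\]
This formula defines $Q_w(\la)$ for complex $w\in L^\infty$ also, and the dependence
on $w$ is holomorphic.

By a \emph{rectangle} we now mean a set
$\Lambda=\{\xi_1<\Re\la<\xi_2,\ -\eta<\Im\la<1\}$ with positive rational
$\xi_1,\xi_2,\eta$. We put $\Lambda_+=\Lambda\cap\{\Im\la>0\}$. For $N\in\mathbb N$,
let $\mathcal F(\Lambda,N)$ be the set of $w\in X$ such that $1_K\Res_w(\la)1_K$
extends holomorphically from $\Lambda_+$ to $\Lambda$, with norm at most $N$. The
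resolvent is continuous in $w$ for $\la\in\Lambda_+$, so $\mathcal F(\Lambda,N)$ is
closed by Vitali's theorem.

Suppose the resolvent of $g_w$ continues meromorphically across a point with
$\Re\la>0$ of the real axis, or of the arc in Theorem~\ref{thm:sharp}. Only countably
many vertical lines contain a pole. Hence $w\in\mathcal F(\Lambda,N)$ for some $N$ and
some thin rectangle $\Lambda$ which contains points below that curve. By the Baire
theorem and the symmetry $\la\mapsto-\bar\la$, it is enough to show that these sets
$\mathcal F(\Lambda,N)$ have no interior points. We use the following lemma, whose
proof is Bernstein's argument for separately analytic functions (see \cite{Sic}).

\begin{lem}\label{lem:var}
Let $w_0$ be an interior point of $\mathcal F(\Lambda,N)$, let $f$ be a test function
supported in the interior of $K$, and let $u_\la=\Res_{w_0}(\la)f$. For $w\in X+iX$ set
\[
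\Phi_w(\la)=\int_Mw\,\bigl((n-2)\,g_{w_0}(\nabla u_\la,\nabla u_\la)
-n\la^2u_\la^2\bigr)\,dv_{g_{w_0}},\qquad\la\in\Lambda_+ ,
\]
where the gradient is that of $g_{w_0}$. Then $\Phi_w$ extends holomorphically to
$\Lambda$. There is a continuous seminorm $p$ on $X$ such that
$|\Phi_w|\le C(p(\Re w)+p(\Im w))$ on each compact subset of $\Lambda$, with $C$
independent of $w$.
\end{lem}

\begin{proof}
Fix a closed disc $\Delta\subset\Lambda_+$. We choose a continuous seminorm $p$,
larger than a large multiple of the supremum norm, such that the following holds
whenever $p(w)\le1$. First, $w_0+tw\in\mathcal F(\Lambda,N)$ for $-1\le t\le1$.
Second, $Q_{w_0+tw}(\la)$ has a uniformly bounded inverse for $\la\in\Delta$ and
complex $|t|\le2$. By linearity it suffices to treat real $w$ with $p(w)\le1$.

The function $F(t,\la)=\pair{Q_{w_0+tw}(\la)^{-1}\iota f}{\iota f}$ extends to
$[-1,1]\times\Lambda$. The extension is bounded by $N\norm f^2$ and holomorphic in
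$\la$, and it is continuous by Vitali's theorem. Its Chebyshev coefficients
\[
c_k(\la)=\frac1{2\pi}\int_0^{2\pi}F(\cos s,\la)\,e^{iks}\,ds
\]
are therefore holomorphic and uniformly bounded on $\Lambda$. For $\la\in\Delta$ we
may move the contour to $\Im s=1$, because $\cosh1<2$. This gives $|c_k|\le Ce^{-k}$
on $\Delta$. By the two-constants theorem, $|c_k|\le Ce^{-\delta k}$ on any given
compact subset of $\Lambda$, with $C$ and $\delta>0$ independent of $w$. For
$\la\in\Delta$,
\[
-\Phi_w(\la)=\pa_tF(0,\la)=2\sum_{k\ge1}c_k(\la)\,T_k'(0),
\]
where $T_k$ are the Chebyshev polynomials. Since $|T_k'(0)|\le k$, the series gives
the extension and the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $g$ be the Euclidean metric on $\R^n$ and let $K$ be the closed unit ball. Let $X$
be the closure, in the norm $\norm{\cdot}_{2,\sigma}$, of the real functions in
$\G^{2,\sigma}$ with compact support in $0<x<1$. We regard its elements as radial
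functions on $\R^n$. By Lemma~\ref{lem:app}(i), $g_w$ satisfies Assumption~\ref{ass}
for every $w\in X$.

Let $\Lambda$ be a rectangle containing points below the arc, and suppose that
$\mathcal F(\Lambda,N)$ has an interior point $w_0$. By density we may suppose that
$w_0$ vanishes for large $r$. Take a radial test function $f\ge0$, $f\ne0$, supported
in $\{r<1/2\}$. Let $\psi_\la(r)$, $r>0$, be the radial solution of
$(\Delta_{g_{w_0}}+\la^2)\psi=0$ which equals $r^{1-n/2}H^{(1)}_{n/2-1}(\la r)$ for
large $r$. It is holomorphic in $\la\in\C\setminus i(-\infty,0]$. For $\Im\la>0$ we
have
\[
u_\la=c(\la)\psi_\la\qquad\text{on }\{r>1/2\}.
\]
The function $c$ is not identically zero, because $u_i>0$ by the maximum principle.
It extends holomorphically to $\Lambda$, because $u_\la$ does so on
$\{1/2<r<1\}$. We can therefore choose $\la_1\in\Lambda$ with
\[
\Im\la_1<0,\qquad\sigma':=|\la_1|-\Re\la_1>\sigma,\qquad c(\la_1)\ne0 .
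\]

Let $\chi(x)$ be a cutoff of Gevrey index $3/2$, equal to $1$ near $0$ and supported
in $|x|\le1/2$. Put $w(x)=\chi(x)e^{-2i\la_1/x}$ for $x>0$, and $w(x)=0$ for $x\le0$.
By Lemma~\ref{lem:app}(i) and (ii), $w\in\G^{2,\sigma'}$. Hence
$w'\in\G^{2,\sigma}$, and the translates $w(\cdot-\e)$ converge to $w$ in
$\G^{2,\sigma}$ as $\e\downarrow0$. Thus $w\in X+iX$.

By the asymptotics of the Hankel functions,
\[
\Phi_w(\la)=c(\la)^2\int_1^\infty\chi(1/r)\,e^{2i(\la-\la_1)r}
\bigl(b(\la)+O(r^{-1})\bigr)\,dr .
\]
Here $b(\la)$ is a non-zero constant multiple of $(n-1)\la$, the integrand is
holomorphic in $\la$, and the error is locally uniform in $\Re\la>0$. The formula
holds on $\Lambda_+$, and hence on $\Lambda\cap\{\Im\la>\Im\la_1\}$. At
$\la=\la_1+i\e$ the integral equals $b(\la_1)/(2\e)+O(|\log\e|)$. So $\Phi_w$ is
unbounded near $\la_1$, which contradicts Lemma~\ref{lem:var}.
\end{proof}

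\begin{rem}
The same proof applies to $-\pa_r^2+w(1/r)$ on the half-line $[0,\infty)$ with the
Dirichlet condition. There $\Phi_w=\int wu_\la^2\,dr$, and $\psi_\la=e^{i\la r}$ for
large $r$; to see that $c\not\equiv0$ one uses $u_{i\tau}>0$ with $\tau$ large. Thus
$\Omega_\sigma$ is also optimal for one-dimensional potentials.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
We take $X=X^s$, and we suppose that $w_0$ is an interior point of some
$\mathcal F(\Lambda,N)$. Fix a real $\la_0\in\Lambda$. Since $g_{w_0}$ is a scattering
metric, the following results of Melrose \cite{Me} apply. For every test function $f$,
the limit $u$ of $u_{\la_0+i\e}$ as $\e\downarrow0$ exists in $H^1_{\rm loc}$, and
\[
u=r^{-\mu}e^{i\la_0r}a(x,y)\quad\text{on }M_\infty,
\]
with $a$ smooth up to $x=0$. Moreover, $(\Delta_{g_{w_0}}+\la_0^2)v=0$ has a non-zero
solution of the form $v=r^{-\mu}(e^{i\la_0r}v_++e^{-i\la_0r}v_-)$, with $v_\pm$ smooth
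up to $x=0$.

By unique continuation, $v$ does not vanish identically in the interior of $K$. We
choose $f$ supported there with $\int fv\,dv_g\ne0$. Then $a_\infty=a(0,\cdot)$ is not
zero. Indeed, otherwise $u$ and $\nabla u$ would be $O(r^{-\mu-1})$, and Green's
formula would give $\int fv\,dv_g=0$.

Let $1<s_0<s-1$, and let $\chi\ge0$ be a non-zero function of Gevrey index $s_0$
supported in $[1,2]$. For large $R$ we set
\[
w_R=\chi(Rx)\,e^{-2i\la_0/x}\,\overline{a_\infty(y)}^{\,2}\in X+iX .
\]
By Lemma~\ref{lem:app}(iii), every continuous seminorm of $w_R$ is at most $e^{o(R)}$.
By Lemma~\ref{lem:var}, $|\Phi_{w_R}|\le e^{o(R)}$ on compact subsets of $\Lambda$. If
$\Delta\subset\Lambda_+$ is a closed disc, then \eqref{eq:conj} shows that $u_\la$,
$\la\in\Delta$, is bounded in $H^1_{-\alpha}$ for some $\alpha>0$. The function $w_R$
is bounded and supported in $\{R/2\le r\le R\}$, so $|\Phi_{w_R}|\le Ce^{-\alpha R}$
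on $\Delta$. The two-constants theorem now gives $\Phi_{w_R}(\la_0)\to0$ as
$R\to\infty$.

On the other hand, $\Phi_{w_R}(\la_0)$ is the integral in Lemma~\ref{lem:var} with $u$
in place of $u_\la$. We have
\[
(n-2)\,g_{w_0}(\nabla u,\nabla u)-n\la_0^2u^2
=-2(n-1)\la_0^2\,r^{1-n}e^{2i\la_0r}\bigl(a_\infty^2+O(r^{-1})\bigr),
\]
and therefore
\[
\Phi_{w_R}(\la_0)=-2(n-1)\la_0^2\,R\int_0^\infty\chi(1/t)\,dt
\int_Y|a_\infty|^4\,dy+O(1).
\]
This is a contradiction, and the first assertion is proved.

For the second, we define $\mathcal F(\Lambda,N)$ in the same way in the Baire space of
all scattering metrics, using a fixed norm on $L^2(K)$. It is closed for the same
reason as before. It has no interior point, because of the first assertion and because
$e^{2w}g\to g$ in the $C^\infty$ topology as $w\to0$ in $X^s$.
\end{proof}

\appendix
\section{Gevrey estimates}

Part (ii) of the following lemma is due to Galkowski and Zworski (\cite{GZ},
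Appendix). We include a short direct proof.

\begin{lem}\label{lem:app}
{\rm(i)} For scalar functions,
$\norm{ab}_{2,\sigma}\le3\norm a_{2,\sigma}\norm b_{2,\sigma}$. In particular,
$e^{a}\in\G^{2,\sigma}$ if $a\in\G^{2,\sigma}$.

{\rm(ii)} Let $\Im z>0$ and $\Re z\ne0$. The function equal to $e^{iz/x}$ for $x>0$
and to $0$ for $x\le0$ belongs to $\G^{2,\sigma}$ with $\sigma=(|z|-|\Re z|)/2$.

{\rm(iii)} Let $1<s_0<s-1$ and $\xi\in\R$, and let $\chi$ be of Gevrey index $s_0$,
with support in $[1,2]$. Then $\norm{\chi(Rx)e^{i\xi/x}}_{s,1}\le e^{o(R)}$ as
$R\to\infty$.
\end{lem}

\begin{proof}
Part (i) follows from the Leibniz formula and $\sum_{j=0}^k\binom kj^{-1}\le3$.

For (ii), write $\Im z=|z|\sin\omega$ with $0<\omega<\pi/2$, and put
$\delta=\tan(\omega/2)$. If $|x'-x|\le\delta x$, then $1/x'$ lies in the disc with
center $1/(x(1-\delta^2))$ and radius $\delta/(x(1-\delta^2))$. Hence
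$|e^{iz/x'}|\le e^{-\kappa/x}$, where
\[
\kappa=\frac{\Im z-\delta|z|}{1-\delta^2},\qquad
\delta\kappa=|z|\sin^2(\omega/2)=\sigma .
\]
By the Cauchy inequality,
\[
|\pa_x^ke^{iz/x}|\le k!\,(\delta x)^{-k}e^{-\kappa/x}\le k!^2(\delta\kappa)^{-k}.
\]
The first bound also shows that all derivatives tend to zero as $x\downarrow0$.

For (iii), let $0<\e\le1/2$ and $1\le Rx\le2$. If $|x'-x|\le\e/R$, then
$|\Im(1/x')|\le4\e R$. The Cauchy inequality and the Leibniz formula give
\[
\bigl|\pa_x^k\bigl(\chi(Rx)e^{i\xi/x}\bigr)\bigr|
\le C\,(CR/\e)^k\,k!^{s_0}\,e^{4|\xi|\e R}.
\]
Let $d=s-s_0>1$. Since $\sup_kL^kk!^{-d}\le\exp(dL^{1/d})$, the norm is at most
\[
C\exp\bigl(4|\xi|\e R+d(CR/\e)^{1/d}\bigr).
\]
As $\e$ is arbitrary, (iii) follows.
\end{proof}

\end{document}
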